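\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mJ}{\mathbf{J}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mW}{\mathbf{W}}
\newcommand{\mX}{\mathbf{X}}
\newcommand{\mY}{\mathbf{Y}}
\newcommand{\mZ}{\mathbf{Z}}
\newcommand{\mS}{\boldsymbol{\Sigma}}
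\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nM}[1]{\|#1\|_{\mM}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Linear-Sized Sparsifiers in Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph with $n$ vertices and $m$ edges has an $\eps$-spectral sparsifier with $O(n/\eps^2)$ edges. Jambulapati, Reis and Tian showed how to find one in time $\tO(m\eps^{-3.5})$, and Vaughn recently lowered the exponent of $1/\eps$ to $3$. We show that a sparsifier of this optimal size can be \emph{maintained} under edge insertions and deletions. For polynomially bounded weights and every $\eps$, the amortized update time is $\log^{O(1)}n$ against an oblivious adversary and $\eps^{-1}\log^{O(1)}n$ against an adaptive one. As a special case, the static problem can be solved in time $m\log^{O(1)}n$, with no dependence on $\eps$ or on the weights.

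Our main tool is a deterministic procedure which repairs a given sparsifier locally after vertices are removed. It damps the sparsification error by a cutoff function that solves a pair of coupled obstacle problems. The error grows by only a constant factor over the entire sequence of removals.
\end{abstract}

\tableofcontents

\section{Introduction}

A reweighted subgraph $H$ of a weighted graph $G$ is an \emph{$\eps$-sparsifier} \cite{ST11} if the two Laplacians satisfy
\[(1-\eps)\mL_G\preceq \mL_H\preceq(1+\eps)\mL_G .\]
Independent sampling gives sparsifiers with $O(n\eps^{-2}\log n)$ edges in nearly-linear time \cite{SS11}. Batson, Spielman and Srivastava \cite{BSS14} removed the logarithm, and their size $O(n/\eps^2)$ is optimal \cite{CKST19}. Sparsifiers of this size are called linear-sized.

Optimal size has been costly in two ways. The first is the dependence on accuracy. Lee and Sun \cite{LS17} construct linear-sized sparsifiers in time $\tO(m\eps^{-6.5})$. The main theorem of Jambulapati, Reis and Tian \cite{JRT24} improves this to $\tO(m\eps^{-3.5})$, and Vaughn \cite{Vau26} obtains $\tO(m\eps^{-3})$ with fewer logarithmic factors. Even after presampling, the last bound is $\tO(m+n\eps^{-5})$.

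The second cost is rigidity. Sampled sparsifiers can be maintained while the graph changes \cite{ADK16,BBP22,PYZ26}, because their edges are chosen almost independently. The weights of a linear-sized sparsifier are instead balanced against each other by a global computation, and deleting edges destroys that balance. In this paper we remove both costs.

\subsection{Our results}

\paragraph{Dynamic linear-sized sparsifiers.} Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$. Let $G$ be an initially empty simple graph on $n$ vertices with weights in $[1,U]$, undergoing $\poly(n)$ edge insertions and deletions. There are randomized algorithms which, with high probability, explicitly maintain an $\eps$-sparsifier of $G$ with $O(n/\eps^2)$ edges, in amortized update time
\begin{enumerate}
\item $\log^{O(1)}(nU)$ against an oblivious adversary, and
\item $\eps^{-1}\log^{O(1)}(nU)$ against an adaptive adversary.
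\end{enumerate}
\end{theorem}

The size bound does not depend on $U$. The table compares Theorem~\ref{thm:main} with earlier dynamic $\eps$-sparsifiers, for $U=\poly(n)$.
\begin{center}
\begin{tabular}{llll}
\hline
 & edges & amortized update time & adversary\\ \hline
\cite{ADK16} & $n\eps^{-2}\log^{O(1)}n$ & $\eps^{-2}\log^{O(1)}n$ & oblivious\\
\cite{PYZ26} & $n\cdot\poly(\eps^{-1}\log n)$ & $\poly(\eps^{-1}\log n)$ & adaptive\\
Theorem~\ref{thm:main} & $O(n\eps^{-2})$ & $\log^{O(1)}n$ & oblivious\\
Theorem~\ref{thm:main} & $O(n\eps^{-2})$ & $\eps^{-1}\log^{O(1)}n$ & adaptive\\ \hline
\end{tabular}
\end{center}

\paragraph{Static sparsifiers.} Inserting the edges one at a time removes the dependence on $\eps$ from the running times of \cite{LS17,JRT24,Vau26}.

\begin{corollary}\label{cor:static}
Given a graph with $n$ vertices, $m$ edges and arbitrary positive weights, and $\eps\in(0,1)$, we can compute an $\eps$-sparsifier with $O(n/\eps^2)$ edges in time $(m+n)\log^{O(1)}n$, with high probability.
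\end{corollary}

\paragraph{Limitations.} Our logarithmic exponents are absolute but very large, so for constant $\eps$ the static algorithms of \cite{JRT24,Vau26} remain faster than Corollary~\ref{cor:static}. Our update times are amortized. We do not know whether they can be made worst-case, or whether the factor $\eps^{-1}$ is necessary against an adaptive adversary.

\subsection{Technical overview}

A sampling-based data structure first reduces the graph to $\tO(n/\eps^2)$ edges. We periodically compute a linear-sized sparsifier of this graph. Between two such computations, inserted edges are simply kept. The problem is to absorb each deletion by restoring only a few edges.

\paragraph{Local repair.} Let $k$ be the weights of the graph and $k+x$ those of its sparsifier, and suppose a vertex set $T$ has been damaged. We use the weights $k_{uv}+\chi_u\chi_vx_{uv}$, where the cutoff $\chi\in[0,1]^V$ vanishes on $T$ and equals $1$ at most vertices. It is natural to make $\chi$ vary by about $\eps$ per edge, but in an expander of degree $\Delta$ this affects $\Delta^{\Omega(1/\eps)}$ vertices.

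We use instead the classical ground state identity \eqref{eq:gs}. It says that the new error matrix is the old one conjugated by $\chi$, minus a diagonal matrix with entries $\chi_u(\mL_x\chi)_u$. Write $\mL_x\chi/\eps$ as the Laplacian of a function $h$. The diagonal term is harmless if $|\nabla h|^2$ satisfies a Hardy inequality, and this holds if $1-\sqrt\chi$ is a potential with source $|\nabla h|^2$. These requirements form a nonlinear system in $\chi$ and $h$. We show that the system is strongly monotone at each of its approximate solutions, so it can be re-solved by a sparse iteration when $T$ grows. The cutoff is always applied to the original $x$, and so the constant-factor loss is paid only once.

\paragraph{Weights.} Local repair needs expanders with a small weight ratio. Sparsifying each weight class separately would lose a factor in the size. We measure the error of each class against a graph that also contains the heavier edges, with capped weights. A log-determinant argument shows that the leverage scores then sum to $O(n)$ over all classes.

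\paragraph{Removing the dependence on $\eps$.} If $1/\eps$ is polylogarithmic, we obtain $x$ from \cite{JRT24} as a black box. Otherwise we sample independently and make a small linear correction to the degrees, after which sharp matrix concentration applies. The resulting $x$ is subgaussian. This lets each vertex ignore oblivious deletions until it has lost an inverse-polylogarithmic fraction of its edges, which pays for repairing it.

\subsection{Related work}

\paragraph{Dynamic sparsification.} The problem was introduced in \cite{ADK16}. Bernstein et al.\ \cite{BBP22} reduced it to expanders using the pruning algorithm of \cite{SW19}, and handled adaptive adversaries by resampling at vertices. Probst Gutenberg, Yeh and Z\"ocklein \cite{PYZ26} brought this approach to accuracy $1\pm\eps$. Our warm start in Appendix~\ref{app:warm} is a variant of these algorithms. Its degree test, and the union bound over histories that analyzes the test, are from \cite{PYZ26}.

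\paragraph{Sharp matrix concentration.} We use the inequalities of \cite{BBvH23,BvH24}. Anand \cite{Ana26} earlier combined degree constraints on dense expanders with \cite{BBvH23} to avoid a polynomial dependence on $1/\eps$, for directed singular-value sparsifiers with $O(n\eps^{-2}\log n)$ arcs. That paper also treats the sparse range with \cite{JRT24}. Section~\ref{sec:init} follows the same division.

\paragraph{Potential theory and local algorithms.} Controlling a signed potential through the squared gradient of its inverse Laplacian is the easy direction of a criterion of Maz'ya and Verbitsky \cite{MV02}. The use of an $\ell_1$ penalty to keep iterates sparse comes from local clustering \cite{FRS19}. Our convergence calculation is the usual one for strongly pseudomonotone variational inequalities \cite{KV14}. Log-determinants are used to sum leverage scores in \cite{CMP16}.

\section{Preliminaries}

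\paragraph{General notation.} The notation $\tO$ hides only powers of $\log(nU)$. ``With high probability'' means with probability $1-n^{-c}$ for any prescribed constant $c$. Arithmetic on reals has unit cost. We assume that $n$ is large and $\eps\ge1/n$, since otherwise $H=G$ suffices. An oblivious adversary fixes the updates in advance, while an adaptive one sees all earlier outputs. Products and powers of vectors are coordinatewise. Matrices are in boldface, $\|\cdot\|$ is the Euclidean or operator norm, and $\nM f^2=f^\top\mM f$.

\paragraph{Graphs.} Let $b_e$ be the signed incidence vector of an edge $e$. For real edge weights $y$, let $\mL_y=\sum_ey_eb_eb_e^\top$ and $\en_y(f)=f^\top\mL_yf$. For a vertex function $\varphi$, put $y^\varphi_{uv}=\varphi_u\varphi_vy_{uv}$. If $\mY-\mL_y$ is diagonal, then expanding both sides gives the \emph{ground state identity}
\begin{equation}\label{eq:gs}
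(\varphi f)^\top\mY(\varphi f)=\en_{y^\varphi}(f)+\sum_uf_u^2\varphi_u(\mY\varphi)_u .
\end{equation}
A graph with at most $nd$ edges can be \emph{split} into a graph of maximum degree at most $d$ on $N\in[n,3n]$ vertices, by distributing the edges at each vertex among copies of it. Inequalities between energies transfer back to the original graph by taking $f$ constant on copies.

\begin{proposition}[Theorem 1, \cite{JRT24}]\label{prop:jrt}
An $\eps$-sparsifier with $O(n/\eps^2)$ edges of a weighted graph with $n$ vertices and $m$ edges can be computed in time $(m+n)\eps^{-3.5}\log^{O(1)}n$, with high probability.
\end{proposition}

\begin{proposition}[Theorems 1.2 and 1.3, \cite{SW19}]\label{prop:sw}
Consider an unweighted graph on $N=O(n)$ vertices with degrees at most $d\le\poly(n)$, and let $\phi\in(0,1)$. In time $\tO(Nd/\phi)$ we can partition its vertices into clusters so that, with high probability, $O(\phi Nd\log^3n)$ edges join different clusters and the set $S$ of remaining edges has the following property.

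As a set $D\subseteq S$ grows, a deterministic algorithm maintains a growing vertex set $P$ with $|P|=O(|D|/(\phi d))$, in total time $\tO(|D|/\phi^2)$. At all times, every $f\in\R^N$ can be shifted by a constant on each cluster so that
\[\frac{\phi^2d}{72}\sum_{u\notin P}f_u^2\le\sum_{uv\in S\setminus D}(f_u-f_v)^2 .\]
\end{proposition}

To obtain this form, add $d$ loops at every vertex. The cited theorems give clusters of conductance $\phi$ whose unpruned parts keep conductance $\phi/6$, with pruned volume $O(|D|/\phi)$. A cluster that has lost a $\phi/10$ fraction of its edges is pruned entirely. The displayed bound is Cheeger's inequality.

\paragraph{Matrices.} Let $\mZ_i$ be fixed symmetric matrices, and let $y$ be a random vector. Since $f^\top(\sum_iy_i\mZ_i)^2f$ is a positive semidefinite form in $y$,
\begin{equation}\label{eq:cov}
\E yy^\top\preceq\diag(s)\quad\Longrightarrow\quad\E\Big(\sum_iy_i\mZ_i\Big)^2\preceq\sum_is_i\mZ_i^2 .
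\end{equation}

\begin{proposition}[\cite{Tro12} for (a) and (b), \cite{BvH24} for (c)]\label{prop:conc}
Let $\mZ=\sum_i\mZ_i$ be a sum of independent symmetric random matrices of dimension $O(n)$. Each conclusion below holds with high probability.
\begin{enumerate}
\item[(a)] If $0\preceq\mZ_i\preceq r\mI$ and $\E\mZ\preceq\mI$, then $\|\mZ-\E\mZ\|=O(\sqrt{r\log n}+r\log n)$.
\item[(b)] If $\mZ_i=\zeta_i\mY_i$ with $\mY_i$ fixed and $\zeta_i\in[-1,1]$ centered, then $\|\mZ\|^2=O(\|\sum_i\mY_i^2\|\log n)$.
\item[(c)] If $\E\mZ_i=0$, $\|\mZ_i\|\le r$, $\|\E\mZ^2\|\le\sigma^2$, and $\E(\Tr\mY\mZ)^2\le v^2\|\mY\|_{\rm F}^2$ for all $\mY$, then
\[\|\mZ\|\le2\sigma+O\big(\sqrt{v\sigma}\log^{3/4}n+v\sqrt{\log n}+r^{1/3}\sigma^{2/3}\log^{2/3}n+r\log n\big).\]
\end{enumerate}
\end{proposition}

\section{Local repair framework}\label{sec:repair}

Fix a graph on $N$ vertices with at most $\Delta$ edges at each vertex. Let $k\ge0$ be edge weights whose weighted degrees are at most $1$. Let $\lam\in(0,1]$ and $\mM=\mL_k+\lam\mI$, so that $\lam\mI\preceq\mM\preceq3\mI$. For a vertex set $T$, define
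\[\cQ_T(f)=\sum_{uv:\ u,v\notin T}k_{uv}(f_u-f_v)^2+2\lam\sum_{u\notin T}f_u^2 .\]

\begin{theorem}\label{thm:repair}
Let $x$ be real weights on the same edges with $-\eps_0\mM\preceq\mL_x\preceq\eps_0\mM$. Suppose vertices are added one at a time to an initially empty set $T$. A deterministic algorithm maintains $\chi\in[0,1]^N$, initially all ones and always vanishing on $T$, such that
\begin{equation}\label{eq:repair}
|\en_{x^\chi}(f)|\le29\,\eps_0\,\cQ_T(f)\quad\text{for all }f\in\R^N .
\end{equation}
After $O(N\Delta)$ preprocessing, the first $t$ additions cause at most $\kappa t$ coordinate changes in $\chi$ and take time $O(\kappa t\Delta)$, where $\kappa=\poly(\lam^{-1}\log(2N))$.
\end{theorem}

Note that $\kappa$ depends on neither $\eps_0$ nor $\Delta$. Put $\mX=\mL_x/\eps_0$, so that $\mX1=0$ and $|a^\top\mX b|\le\nM a\nM b$. Define
\[\Gamma(a,b)_u=\sum_vk_{uv}(a_u-a_v)(b_u-b_v)+\lam a_ub_u,\qquad\Gamma(a)=\Gamma(a,a).\]
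Then $\Gamma(a,b)^2\le\Gamma(a)\Gamma(b)$ coordinatewise, and $\sum_u\Gamma(a)_u\le2\nM a^2$. Our unknown is a pair $z=(\psi,h)$ in the box
\[\cZ_T=\{(\psi,h)\in[0,1]^N\times\R^N:\ \psi=1\text{ on }T,\ \|h\|_\infty\le2/\sqrt\lam\}.\]
We write $\omega=1-\psi$ and $\chi=\omega^2$, and define
\[\Phi(\psi,h)=\big(\mM\psi-\Gamma(h),\ 36\,\mM h-\mX\chi\big).\]

\begin{definition}\label{def:sol}
A point $z\in\cZ_T$ is a \emph{$\theta$-solution for $T$} if there is a \emph{residual} $r$ with $\|r\|_\infty\le\theta$ such that $\ip{\Phi(z)+r}{z'-z}\ge0$ for all $z'\in\cZ_T$.
\end{definition}

Since $\cZ_T$ is a box, the inequality holds separately in each coordinate. Thus a valid $r_i$ of least magnitude, which is $0$ or $-\Phi_i(z)$, can be read off from $z_i$, $\Phi_i(z)$ and $T$. Also, every $\lam$-solution satisfies
\begin{equation}\label{eq:super}
(\mM\psi)_u\ge\Gamma(h)_u-\lam\quad\text{whenever }\psi_u<1 .
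\end{equation}

\paragraph{Approximate solutions give good cutoffs.}

\begin{lemma}\label{lem:good}
If $z$ is a $\lam$-solution for $T$, then \eqref{eq:repair} holds, and for all $f$,
\begin{equation}\label{eq:mult}
\nM{\omega f}^2+\sum_uf_u^2\omega_u\Gamma(h)_u\le\cQ_T(f)\le2\nM f^2 .
\end{equation}
\end{lemma}
\begin{proof}
Where $\omega_u>0$, \eqref{eq:super} gives $(\mM\omega)_u=\lam-(\mM\psi)_u\le2\lam-\Gamma(h)_u$. As $\omega\in[0,1]^N$ vanishes on $T$, \eqref{eq:gs} with $\mY=\mM$ and $\varphi=\omega$ proves \eqref{eq:mult}.

Let $\tilde f=\omega f$. By \eqref{eq:gs} with $\mY=\mX$ and $\varphi=\chi$,
\[\eps_0^{-1}\en_{x^\chi}(f)=(\omega\tilde f)^\top\mX(\omega\tilde f)-\ip{\tilde f^2}{\mX\chi}.\]
Applying \eqref{eq:mult} twice, the first term has magnitude at most $\nM{\omega\tilde f}^2\le2\nM{\tilde f}^2\le2\cQ_T(f)$.

For the second term, suppose $\tilde f_u\ne0$. Then $\psi_u<1$, so $\lam h_u^2\le\Gamma(h)_u\le(\mM\psi)_u+\lam\le3$. Hence $h_u$ is interior to its interval, and $|(36\mM h-\mX\chi)_u|\le\lam$. It follows that
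\[|\ip{\tilde f^2}{\mX\chi}|\le36|\ip{\tilde f^2}{\mM h}|+\lam\|\tilde f\|^2\le36|\ip{\tilde f^2}{\mM h}|+\cQ_T(f).\]
Finally, by Cauchy--Schwarz, $\omega^2\le\omega$ and \eqref{eq:mult},
\begin{align*}
|\ip{\tilde f^2}{\mM h}|&\le\sum_{uv}k_{uv}|\tilde f_u-\tilde f_v|\,|\tilde f_u+\tilde f_v|\,|h_u-h_v|+\lam\sum_u\tilde f_u^2|h_u|\\
&\le\nM{\tilde f}\Big(2\sum_u\tilde f_u^2\Gamma(h)_u\Big)^{1/2}\le\cQ_T(f)/\sqrt2 .
\end{align*}
The claim follows since $3+36/\sqrt2<29$.
\end{proof}

\paragraph{Monotonicity at a solution.} The map $\Phi$ need not be monotone on the whole box. The next lemma recovers monotonicity when one of the two points compared is a solution.

\begin{lemma}\label{lem:mono}
The map $\Phi$ is $\Lambda$-Lipschitz on $\cZ_\emptyset$, for $\Lambda=140/\sqrt\lam$. If $z$ is a $\lam$-solution for $T$ with residual $r$, then
\[\ip{\Phi(z')+r}{z'-z}\ge\tfrac\lam4\|z'-z\|^2\quad\text{for all }z'\in\cZ_T .\]
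\end{lemma}
\begin{proof}
Write $z'=(\psi',h')$ and $(a,b)=z'-z$. We have $\Gamma(h')-\Gamma(h)=\Gamma(h+h',b)$ and $\Gamma(h+h')_u\le80/\lam$, so $\|\Gamma(h')-\Gamma(h)\|^2\le(480/\lam)\|b\|^2$. The other three terms of $\Phi$ have Lipschitz constants at most $3$, $108$ and $6$. This proves the first claim.

Let $\nu$ be the $\psi$-block of $\Phi(z)+r$, and let $\Xi=\sum_u|\nu_ua_u|$. Every coordinate of $\ip{\Phi(z)+r}{z'-z}$ contributes a nonnegative amount, so this inner product is at least $\Xi$. With $\chi'=(1-\psi')^2$, we get
\begin{equation}\label{eq:expand}
\ip{\Phi(z')+r}{z'-z}\ge\Xi+\nM a^2+36\nM b^2-\ip a{\Gamma(h')-\Gamma(h)}-b^\top\mX(\chi'-\chi).
\end{equation}

Let $\varphi=1+\psi\in[1,2]^N$. Then $\mM\varphi=\mM\psi+\lam\ge0$. This follows from \eqref{eq:super} where $\psi_u<1$, and elsewhere from the fact that $\psi_u$ is a maximum of $\psi$. Applying \eqref{eq:gs} to $f=a/\varphi$ gives $\sum_ua_u^2(\mM\varphi)_u\le2\nM a^2$. Since $\Gamma(h)\le\mM\varphi+|\nu|$ and $|a|\le1$, we obtain the Hardy inequality
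\[\sum_ua_u^2\Gamma(h)_u\le2\nM a^2+\Xi .\]
Therefore
\begin{align*}
\ip a{\Gamma(h')-\Gamma(h)}=\ip a{2\Gamma(h,b)+\Gamma(b)}&\le\tfrac14\sum_ua_u^2\Gamma(h)_u+5\sum_u\Gamma(b)_u\\
&\le\tfrac12\nM a^2+\tfrac14\Xi+10\nM b^2 .
\end{align*}
Next, $\chi'-\chi=a^2-2\omega a$. Here $\nM{a^2}\le2\nM a$ because $|a|\le1$, and $\nM{\omega a}\le\sqrt2\nM a$ by \eqref{eq:mult}. So
\[b^\top\mX(\chi'-\chi)\le5\nM a\nM b\le\tfrac14\nM a^2+25\nM b^2 .\]
The right side of \eqref{eq:expand} is thus at least $\frac14\nM a^2+\nM b^2\ge\frac\lam4\|z'-z\|^2$.
\end{proof}

\paragraph{Updating a solution locally.}

\begin{lemma}\label{lem:batch}
Let $z^0$ be a $\theta$-solution for $T_0$, with $z^0$ and $\Phi(z^0)$ stored in arrays. Let $T\supseteq T_0$ have $t$ additional vertices, and let $\delta>0$ satisfy $\theta+2\delta\le\lam$. In time $t\Delta\cdot\poly(\delta^{-1}\log(2N))$ we can update the arrays to a $(\theta+2\delta)$-solution for $T$. It differs from $z^0$ in $t\cdot\poly(1/\delta)$ coordinates.
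\end{lemma}
\begin{proof}
Let $r$ be the residual of $z^0$. Obtain $z^1$ from $z^0$ by setting $\psi=1$ on $T$. Put $\eta=\lam/(4\Lambda^2)$. Starting from $z^1$, we iterate the map
\[z\mapsto z^+=\arg\min_{y\in\cZ_T}\ \ip{\Phi(z)+r}y+\delta\|y-z^1\|_1+\frac1{2\eta}\|y-z\|^2 .\]
The optimality condition says that, for some subgradient $\sigma$ of $\|\cdot-z^1\|_1$ at $z^+$,
\begin{equation}\label{eq:opt}
\ip{\Phi(z)+r+\delta\sigma+\eta^{-1}(z^+-z)}{y-z^+}\ge0\quad\text{for all }y\in\cZ_T .
\end{equation}
The map is continuous, so by Brouwer's theorem it has a fixed point $z^*$. Let $\sigma^*$ be the corresponding subgradient. By \eqref{eq:opt}, $z^*$ is a $\lam$-solution for $T$ with residual $r+\delta\sigma^*$.

\emph{Convergence.} Apply Lemma~\ref{lem:mono} at $z^*$ with $z'=z^+$. Using $\ip{\sigma-\sigma^*}{z^+-z^*}\ge0$, and then \eqref{eq:opt} with $y=z^*$, we find
\begin{align*}
\tfrac{\eta\lam}2\|z^+-z^*\|^2&\le2\eta\ip{\Phi(z^+)-\Phi(z)}{z^+-z^*}+2\ip{z-z^+}{z^+-z^*}\\
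&\le\eta^2\Lambda^2\|z^+-z^*\|^2+\|z-z^*\|^2-\|z^+-z^*\|^2 .
\end{align*}
Hence $(1+\eta\lam/4)\|z^+-z^*\|^2\le\|z-z^*\|^2$.

\emph{Distance.} At the fixed point, \eqref{eq:opt} with $y=z^1$ gives $\ip{\Phi(z^*)+r}{z^*-z^1}\le0$. Since $z^*\in\cZ_{T_0}$, Lemma~\ref{lem:mono} at $z^0$ yields
\[\tfrac\lam4\|z^*-z^0\|^2\le\ip{\Phi(z^*)+r}{z^1-z^0}\le3t .\]
The last step uses that $z^1-z^0$ has at most $t$ nonzero entries, all in $[0,1]$, and that the $\psi$-block of $\Phi(z^*)+r$ is at most $3$. So all iterates lie within $O(\sqrt{t/\lam})$ of $z^0$. After $\poly(1/\lam)\log(2N/\delta)$ steps we have $(\Lambda+\eta^{-1})\|z^+-z\|\le\delta$. At that point \eqref{eq:opt} shows that $z^+$ is a $(\theta+2\delta)$-solution for $T$.

\emph{Sparsity.} Let $i$ be a coordinate other than the $t$ newly fixed ones, and suppose
\[|\Phi_i(z)-\Phi_i(z^0)-\eta^{-1}(z_i-z_i^0)|\le\delta .\]
Choose $\sigma_i\in[-1,1]$ to cancel this quantity. Then coordinate $i$ of \eqref{eq:opt} holds with $z_i^+=z_i^0$, by Definition~\ref{def:sol} for $z^0$. Therefore each iterate differs from $z^0$ in at most $t+(\Lambda+\eta^{-1})^2\|z-z^0\|^2/\delta^2=t\cdot\poly(1/\delta)$ coordinates. We compute $\Phi(z)-\Phi(z^0)$, and from it $z^+$, by scanning the at most $\Delta$ edges at each such coordinate.
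\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
The point $z=0$ is a $0$-solution for $\emptyset$. Let $\delta=\lam/(2\log_2(2N))$. At the $t$-th addition, let $2^i$ be the largest power of two dividing $t$. We restore the solution from time $t-2^i$ by undoing changes kept on a stack, and apply Lemma~\ref{lem:batch} to the last $2^i$ vertices.

The current solution then results from one application of the lemma per nonzero binary digit of $t$. It is therefore a $\lam$-solution, and Lemma~\ref{lem:good} gives \eqref{eq:repair}. The batches up to time $t$ have total size $O(t\log(2N))$, and each is undone at most once. This gives the bounds on time and changes.
\end{proof}

\section{Initial sparsifiers}\label{sec:init}

In this section we bring a sparse graph into the setting of Theorem~\ref{thm:repair}. The graph is simple, has weights $w_e\in[1,U]$, and has at most $Bn/\eps^2$ edges. Here $B$ is an integer with $\log_2(nU)\le B\le n$; in particular $B$ is large. Set
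\[\Delta=\lceil B/\eps^2\rceil,\qquad\phi=B^{-6},\qquad g=B^{20},\qquad\lam=g^{-3}.\]
We assume that either $\eps\ge1/B$ (the \emph{coarse case}) or $\eps\le\lam^7$ (the \emph{fine case}). If neither holds, we replace $B$ by $\lceil1/\eps\rceil\le B^{420}$, which leads to the coarse case.

\subsection{Decomposition into levels}

Split the graph so that it has degrees at most $\Delta$ and $N\le3n$ vertices. An edge has \emph{level} $j$ if $g^j\le w_e<g^{j+1}$. There are at most $B$ levels.

Let $S_{-1}$ be the set of all edges. For $j=0,1,\dots$, apply Proposition~\ref{prop:sw} with $d=\Delta$ to the edges of $S_{j-1}$ of level at least $j$, and let $S_j$ be those that lie inside clusters. Beyond the last level, $S_j=\emptyset$. Let $E_j$ be the set of level-$j$ edges in $S_j$. The number of edges in no $E_j$ is $O(B\phi N\Delta\log^3n)=O(n/\eps^2)$.

Level $j$ uses the following weights and matrix. We omit the index $j$ when it is fixed.
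\[k_e=\frac{\min(w_e,g^{j+2})}{g^{j+2}\Delta}\quad(e\in S_j),\qquad\mM=\mL_k+\lam\mI .\]
We have $1/(g^2\Delta)\le k_e\le1/\Delta$ on $S_j$. Moreover $k_e\le1/(g\Delta)$ on $E_j$, and $k_e=1/\Delta$ on $S_{j+2}$. An edge of level $i$ lies in $S_j$ only if $j\le i$, so
\begin{equation}\label{eq:overlap}
\sum_{j:\ e\in S_j}\min(w_e,g^{j+2})\le4w_e .
\end{equation}

The rest of the section proves the following.

\begin{proposition}\label{prop:init}
In time $n\eps^{-2}B^{O(1)}$ we can compute, for every level $j$, a vector $x\in\R^{E_j}$ such that with high probability:
\begin{enumerate}
\item $k_e+x_e\ge0$ on $E_j$, and over all levels only $O(n/\eps^2)$ of these numbers are nonzero.
\item $-\eps_0\mM\preceq\mL_x\preceq\eps_0\mM$, where $\eps_0=63\eps$.
\item In the fine case, let $\rho=\eps^2/\lam^2$. Then $\|x\|_\infty\le\rho$, and $x=\mJ\zeta$ for a matrix with $\|\mJ\|\le\rho$. Here $\zeta$ is drawn after $\mJ$, with independent centered entries in $[-1,1]$.
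\end{enumerate}
\end{proposition}

\subsection{The coarse case via contraction}

Given weights $y\ge0$ and a map $\pi$ from vertices to vertices, the \emph{contracted graph} replaces each edge $uv$ by $\pi(u)\pi(v)$, drops loops and merges parallel edges. We \emph{lift} a reweighting of it by placing each weight on one of the corresponding original edges.

\begin{lemma}\label{lem:lift}
Suppose that the weighted degrees in each fiber of $\pi$ sum to at most $W$. If $y'$ is the lift of an $\eps$-sparsifier of the contracted graph, then for all $f$,
\[\big|\en_{y'}(f)^{1/2}-\en_y(f)^{1/2}\big|\le\eps\,\en_y(f)^{1/2}+6\sqrt W\,\|f-f\circ\pi\| .\]
\end{lemma}
\begin{proof}
A sparsifier at most doubles weighted degrees, so both $y$ and $y'$ have weighted degrees at most $2W$. Hence both seminorms $\en_y^{1/2}$ and $\en_{y'}^{1/2}$ are at most $2\sqrt W\|f-f\circ\pi\|$ on $f-f\circ\pi$. On $f\circ\pi$ they agree up to a factor $1\pm\eps$. The triangle inequality gives the claim.
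\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:init}, coarse case]
Here $\Delta\le B^3$. For level $j$, take a rooted spanning forest of $S_{j+2}$, and repeatedly detach a minimal rooted subtree with at least $B$ vertices. This removes at most $N/B$ edges and leaves trees with at most $s=\Delta B$ vertices each. Let $\pi$ send every vertex to the root of its tree, and contract $(E_j,k)$ by $\pi$.

Let $\rk$ denote the number of edges in a spanning forest. The contracted graph has rank at most $\rk S_j-\rk S_{j+2}+N/B$. These bounds sum to at most $3N$, so the contracted graphs have at most $6N$ non-isolated vertices in total. Apply Proposition~\ref{prop:jrt} to their disjoint union, padded to $6N$ vertices, and let $k+x$ be the lift at each level. This gives Item 1 and the running time.

Lemma~\ref{lem:lift} applies with $W=s/g$. Tree edges have $k_e=1/\Delta$, so Cauchy--Schwarz along tree paths gives $\|f-f\circ\pi\|^2\le s^2\Delta\nM f^2$. Since $s^3\Delta/g\le B^{-5}\le\eps^2$, the square roots of the two energies on $E_j$ differ by at most $7\eps\nM f$. Their sum is then at most $9\nM f$, which proves Item 2.
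\end{proof}

\subsection{The fine case via degree correction}

For $e\in E_j$, define the leverage score $\ell_e=k_eb_e^\top\mM^{-1}b_e$ using the data of level $j$.

\begin{lemma}\label{lem:lev}
We have $\sum_j\sum_{e\in E_j}\ell_e\le8N$.
\end{lemma}
\begin{proof}
Let $\mY_j=\lam\mI+\Delta^{-1}\sum_{e\in S_j}b_eb_e^\top$, so $\lam\mI\preceq\mY_j\preceq3\mI$. At level $j$, let $\mZ=\sum_{e\in E_j}k_eb_eb_e^\top$. The sets $E_j$ and $S_{j+2}$ are disjoint subsets of $S_j$. Hence $\mM\succeq\mY_{j+2}+\mZ$ and $\mY_j\succeq\mY_{j+2}+g\mZ$. If $\nu_i$ are the eigenvalues of $\mY_{j+2}^{-1}\mZ$, then concavity of the logarithm gives
\[\Tr(\mZ\mM^{-1})\le\sum_i\min(\nu_i,1)\le\sum_i\frac{\log(1+g\nu_i)}{\log(1+g)}\le\frac{\log\det\mY_j-\log\det\mY_{j+2}}{\log g}.\]
The sum over $j$ is at most $2N\log(3/\lam)/\log g\le8N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:init}, fine case]
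Fix a level. The number $b_e^\top\mM^{-1}b_e$ is an effective resistance in the graph where every vertex is also joined to a new vertex with weight $\lam$. So \cite{SS11} computes estimates $\ell_e\le\tilde\ell_e\le4\ell_e$ in nearly-linear time.

Let $p_e=\min(1,\tilde\ell_e/\eps^2)$. We set $x_e=0$ if $p_e=1$, and from now on consider only the other edges of $E_j$. As $k_e\ge1/(g^2\Delta)\ge2\lam\eps^2$ and $\mM\preceq3\mI$, we have
\[p_e\ge\lam,\qquad\ell_e/p_e\le\eps^2,\qquad a_e:=k_e/p_e\le1/(\lam\Delta)\le a:=\eps^2/\lam .\]
Write $\mZ_e=\mM^{-1/2}b_eb_e^\top\mM^{-1/2}$ and $\cA(y)=\sum_ey_e\mZ_e$. Then $\|a_e\mZ_e\|\le\eps^2$ and $\sum_ep_ea_e\mZ_e\preceq\mI$.

\emph{A reservoir.} Put each edge in a set $R$ independently with probability $p_e$. Let $\mC$ be the unsigned edge-vertex incidence matrix. Define $\mu=\lam^6\eps^2$ and
\[\mS=\diag(p_ea_e^2),\quad\mS_R=\diag(a_e^21_{e\in R}),\quad\mQ=\mC^\top\mS\mC,\quad\mQ_R=\mC^\top\mS_R\mC .\]
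We have $\E\mQ_R=\mQ$ and $a^2/\mu\le\lam^6$. Apply Proposition~\ref{prop:conc}(a) twice, conjugating by $(\mQ+\mu\mI)^{-1/2}$ the first time. With high probability,
\begin{equation}\label{eq:res}
\mQ\preceq2(\mQ_R+\mu\mI),\qquad\sum_{e\in R}a_e\mZ_e\preceq2\mI .
\end{equation}
Fix such an $R$. For $t=\lam^{-8}$ we have $\|\mQ_R\|\le2/(\lam^2\Delta)\le t\mu$. Define the approximate inverse
\[\mP=\frac1{t\mu}\sum_{i=0}^{t-1}\Big(\mI-\frac{\mQ_R}{t\mu}\Big)^i ,\]
which can be applied in time $O(tN\Delta)$. Checking each eigenvalue of $\mQ_R$ shows that
\[0\preceq\mP\preceq\mu^{-1}\mI,\qquad0\preceq\mI-\mQ_R\mP=\Big(\mI-\frac{\mQ_R}{t\mu}\Big)^t\preceq\mu(\mQ_R+\mu\mI)^{-1}.\]
Together with \eqref{eq:res}, this gives $\mP\mQ\mP\preceq4\mP$. Hence $\mW=\mS_R^{1/2}\mC\mP\mC^\top\mS^{1/2}$ has $\|\mW\|^2\le4\|\mQ_R\mP\|\le4$. The matrix $\mJ_0=\mS^{1/2}-\mS_R^{1/2}\mW$ satisfies $\mC^\top\mJ_0=(\mI-\mQ_R\mP)\mC^\top\mS^{1/2}$, and so
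\begin{equation}\label{eq:J}
\|\mJ_0\|\le3a,\qquad\|\mC^\top\mJ_0\|^2\le2\mu .
\end{equation}

\emph{The sample.} For $e\notin R$, let $\xi_e=(\beta_e-p_e)/\sqrt{p_e}$, where the $\beta_e$ are independent Bernoulli$(p_e)$ variables. Let $\xi_e=0$ on $R$. These variables are centered, with variance at most $1$ and magnitude at most $\lam^{-1/2}$. We output $x=\mJ_0\xi$.

For $e\notin R$ we have $k_e+x_e=a_e\beta_e$ and $|x_e|\le a$. For $e\in R$, the entry $x_e$ is a linear form in $\xi$ whose coefficients have squared norm at most $2a^4\|\mP\mQ\mP\|\le8a^4/\mu$. By Hoeffding's inequality and $\eps\le\lam^7$, with high probability
\[|x_e|=O(\eps^3\lam^{-11/2}\sqrt{\log n})\le\lam\eps^2\le k_e\qquad(e\in R).\]
So $k+x\ge0$. Its support consists of $R$, the edges with $\beta_e=1$, and the edges with $p_e=1$. Lemma~\ref{lem:lev} and a Chernoff bound now give Item 1. Item 3 holds with $\mJ=\lam^{-1/2}\mJ_0$ and $\zeta=\lam^{1/2}\xi$.

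\emph{The error.} The vectors $\mS^{1/2}\xi$ and $\mS_R^{1/2}\mW\xi$ have covariance at most $\mS$ and $4\mS_R$, respectively. Using $(\mY-\mY')^2\preceq2\mY^2+2\mY'^2$, then \eqref{eq:cov} and \eqref{eq:res},
\[\E\,\cA(x)^2\preceq2\sum_ep_e(a_e\mZ_e)^2+8\sum_{e\in R}(a_e\mZ_e)^2\preceq18\eps^2\mI .\]
The graph is simple, so $\|\mL_y\|_{\rm F}^2=\|\mC^\top y\|^2+2\|y\|^2$ for all $y$. By \eqref{eq:J},
\[\|\cA(\mJ_0y)\|_{\rm F}^2\le\lam^{-2}(2\mu+18a^2)\|y\|^2\le4\lam^4\eps^2\|y\|^2 .\]
Expand $\cA(x)$ as a sum over the independent coordinates of $\xi$. Proposition~\ref{prop:conc}(c) applies with $\sigma=5\eps$, $v=2\lam^2\eps$ and $r=2\lam^{3/2}\eps$. Since $\log n\le B$ and $\lam=B^{-60}$, it gives $\|\cA(x)\|\le11\eps$. This proves Item 2.
\end{proof}

\section{Dynamic linear-sized sparsifiers}

\subsection{Sparse graphs}

\begin{theorem}\label{thm:compress}
In the setting of Theorem~\ref{thm:main}, suppose $G$ never has more than $Bn/\eps^2$ edges, for an integer $B\ge\log_2(nU)$. With high probability, we can maintain an $O(\eps)$-sparsifier with $O(n/\eps^2)$ edges. The amortized update time is $B^{O(1)}$ against an oblivious adversary, and $\eps^{-1}B^{O(1)}$ against an adaptive one.
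\end{theorem}

If $B>n$, we can afford to apply Proposition~\ref{prop:jrt} after every update. Otherwise we use the notation of Section~\ref{sec:init}. Let $1\le\kappa\le B^{O(1)}$ be as in Theorem~\ref{thm:repair}, and set
\[\gamma=\lam^7/\kappa\ \ \text{(oblivious adversary)},\qquad\gamma=\lam^4\eps\ \ \text{(adaptive adversary)},\qquad q=\lfloor\gamma\Delta\rfloor .\]

\paragraph{The algorithm.} We work in epochs. An epoch starts by running Section~\ref{sec:init} on the current graph, and then handles $\lfloor\gamma n/(B\kappa\eps^2)\rfloor$ updates. The next update starts a new epoch. The first epoch has an empty graph and needs no preprocessing. Edges inserted during the epoch, and edges in no $E_j$, are kept in $H$ with their own weights until they are deleted.

At each level $j$, extend $x$ by zero to $S_j$. Let $D$ be the set of edges of $S_j$ deleted so far. When an edge is deleted, we also add it to a set $F$ if each endpoint lies on at most $q$ edges of $D$, counting the new one. Thus $F$ has maximum degree at most $q$. Let $\mA$ be the adjacency matrix of $F$ with weights $x$. We run Theorem~\ref{thm:repair} on $(S_j,k,x)$, and add a vertex $u\notin T$ to $T$ whenever
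\begin{enumerate}
\item $u$ enters the set $P$ of Proposition~\ref{prop:sw},
\item $u$ lies on more than $q$ edges of $D$, or
\item $|(\mA\chi)_u|>\lam\eps$.
\end{enumerate}
The rules are applied until none is triggered. An edge $uv\in E_j\setminus D$ receives the weight
\[g^{j+2}\Delta\,(k_{uv}+\chi_u\chi_vx_{uv})\]
in $H$. This is nonnegative because $k_{uv}$ and $k_{uv}+x_{uv}$ are.

The third rule could cause a cascade, and $\chi$ depends on $x$. The next lemma handles both issues.

\begin{lemma}\label{lem:alarm}
With high probability, throughout the epoch $\|\mA\|\le\lam\eps$, and at most half of the vertices in $T$ were added by the third rule.
\end{lemma}
\begin{proof}
In the coarse case $q=0$, so $\mA=0$. In the fine case with an adaptive adversary, each row of $\mA$ has $\ell_1$ norm at most $q\rho\le2B\lam^2\eps\le\lam\eps$. In both situations the claim holds for every update sequence.

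It remains to treat the fine case with an oblivious adversary. Now the sequence of sets $F$ is independent of $\zeta$, and $q\rho^2\le2B\lam^3\eps^2/\kappa$. For fixed $F$, write $\mA=\sum_i\zeta_i\mY_i$. Applying \eqref{eq:cov} to $\mJ$ times a vector of random signs gives $\sum_i\mY_i^2\preceq q\rho^2\mI$. By Proposition~\ref{prop:conc}(b), $\|\mA\|=O(B\lam^{3/2}\eps)\le\lam\eps$.

Suppose the third rule fires for the $r$-th time when the other rules have added fewer than $r$ vertices. For $i\le r$, let $u_i$, $F_i$ and $\chi^i$ be the vertex, the set $F$ and the cutoff at the $i$-th firing. Let $\sigma_i$ be the sign of the violation. Round $\chi^i$ down to multiples of $1/\Delta$, obtaining $\bar\chi^i$. This changes the tested quantity by at most $q\rho/\Delta\le\lam\eps/2$. Hence
\[\ip\alpha x:=\sum_{i\le r}\sigma_i\sum_{v:\ u_iv\in F_i}\bar\chi^i_v\,x_{u_iv}>r\lam\eps/2 .\]
The $u_i$ are distinct, so $\|\alpha\|^2\le4rq$.

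The vector $\alpha$ is determined by the triples $(u_i,\sigma_i,|F_i|)$, together with the triples $(i,v,\bar\chi_v^i)$ for which $\bar\chi_v^i\ne\bar\chi_v^{i-1}$, where $\bar\chi^0=1$. By Theorem~\ref{thm:repair}, there are at most $2\kappa r$ triples of the second kind. So $\alpha$ belongs to a family of $n^{O(\kappa r)}$ vectors that does not depend on $\zeta$. For each member, Hoeffding's inequality bounds the probability of the last display by
\[\exp\Big(-\frac{(r\lam\eps/2)^2}{8rq\rho^2}\Big)\le\exp\Big(-\frac{\kappa r}{64B\lam}\Big).\]
As $1/(B\lam)\ge\log^{59}n$, a union bound over the family and over $r\ge1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
By a union bound, Propositions~\ref{prop:sw} and~\ref{prop:init} and Lemma~\ref{lem:alarm} hold at every level of every epoch.

\emph{Accuracy.} Fix a level and a function $f$. Let $\en(f)=\sum_{uv\in S_j\setminus D}k_{uv}(f_u-f_v)^2$, and let $y$ be the restriction of $x$ to $F$. Every edge of $D\setminus F$ has an endpoint in $T$, where $\chi$ vanishes. So this level contributes
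\[g^{j+2}\Delta\,\big(\en_{x^\chi}(f)-\en_{y^\chi}(f)\big)\]
to $f^\top(\mL_H-\mL_G)f$. None of these energies changes if $f$ is shifted by a constant on each cluster. Since $P\subseteq T$ and $\lam\le\phi^2/(72g^2)$, Proposition~\ref{prop:sw} lets us assume that
\[\lam\sum_{u\notin T}f_u^2\le\en(f).\]
The deleted edges that appear in $\cQ_T(f)$ all lie in $F$. They contribute at most $2(q/\Delta)\sum_{u\notin T}f_u^2\le2\en(f)$. Thus $\cQ_T(f)\le5\en(f)$, and \eqref{eq:repair} gives $|\en_{x^\chi}(f)|\le145\eps_0\en(f)$. By \eqref{eq:gs} with $\mY=-\mA$, the third rule and Lemma~\ref{lem:alarm},
\[|\en_{y^\chi}(f)|=\Big|\sum_uf_u^2\chi_u(\mA\chi)_u-(\chi f)^\top\mA(\chi f)\Big|\le2\lam\eps\sum_{u\notin T}f_u^2\le2\eps\,\en(f).\]
Summing over the levels with \eqref{eq:overlap} yields $|f^\top(\mL_H-\mL_G)f|=O(\eps)f^\top\mL_Gf$.

\emph{Size.} The first two rules add $O(|D|/(\phi\Delta))+2|D|/(q+1)$ vertices. By Lemma~\ref{lem:alarm}, $|T|=O(|D|/(\gamma\Delta))$. An edge with $k_e+x_e=0$ can be in $H$ only if $\chi\ne1$ at one of its endpoints. There are at most $\kappa|T|\Delta=O(\kappa|D|/\gamma)$ such edges per level. By the choice of epoch length, their total number is $O(n/\eps^2)$. The same bound holds for all other edges of $H$.

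\emph{Time.} When one coordinate of $\chi$ changes, we update $H$ and $\mA\chi$ in time $O(\Delta)$. Including pruning and Theorem~\ref{thm:repair}, a level therefore costs $|D|B^{O(1)}/\gamma$. Starting an epoch costs $n\eps^{-2}B^{O(1)}$, which we charge to the at least $\gamma n/(B\kappa\eps^2)$ updates since the previous start. The amortized time is $B^{O(1)}/\gamma$, as claimed.
\end{proof}

\subsection{General graphs}

We reduce to Theorem~\ref{thm:compress} with the following warm start, which is proved in Appendix~\ref{app:warm}.

\begin{proposition}\label{prop:warm}
In the setting of Theorem~\ref{thm:main}, with high probability we can maintain an $\eps$-sparsifier with $\tO(n/\eps^2)$ edges and weights in $[1,nU]$. The amortized update time is $\tO(1)$ against an oblivious adversary, and $\tO(1/\eps)$ against an adaptive one.
\end{proposition}

Composing the adaptive bounds of the two results would give $\tO(\eps^{-2})$. To avoid this, we use one more property of the warm start, also proved in Appendix~\ref{app:warm}. Call the number of edge changes in the output the \emph{recourse}.

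\begin{lemma}\label{lem:rec}
Against an adaptive adversary, the sparsifier of Proposition~\ref{prop:warm} has amortized recourse $\tO(1/\eps)$. Moreover, when it is the input to Theorem~\ref{thm:compress}, that algorithm can be run so that it spends amortized time $\tO(1/\eps)$ per update of $G$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Maintain the sparsifier $G'$ of Proposition~\ref{prop:warm}. After each update of $G$, pass the changes in $G'$ to Theorem~\ref{thm:compress}, deletions first, with $B=\log^{O(1)}(nU)$. For an oblivious adversary there are $\tO(1)$ amortized changes. They are independent of the random choices of the second algorithm, so each costs $\tO(1)$. For an adaptive adversary, apply Lemma~\ref{lem:rec}. The output is an $O(\eps)$-sparsifier of $G$, and we rescale $\eps$ by a constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:static}]
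Merge parallel edges. Let class $j$ consist of the edges with weights in $[n^{10j},n^{10j+10})$. Contract each nonempty class $j$ by a map $\pi_j$ that sends each component of the classes $\ge j+2$ to one of its vertices. The ranks of the contracted graphs telescope to at most $2n$. After rescaling each graph, their disjoint union fits on $4n$ vertices and has weights in $[1,n^{12}]$. Sparsify it by inserting its edges into Theorem~\ref{thm:main}, undo the scaling, and lift.

Lemma~\ref{lem:lift} applies to class $j$ with $W_j=n^{10j+12}$, and
\[\sum_jW_j\|f-f\circ\pi_j\|^2\le\sum_jn^{10j+14}\sum_{uv\text{ of class}\ge j+2}(f_u-f_v)^2\le2n^{-6}f^\top\mL_Gf\le\eps^2f^\top\mL_Gf .\]
By the triangle inequality in $\ell_2$ over the classes, the result is an $O(\eps)$-sparsifier.
\end{proof}

\appendix
\section{The warm start}\label{app:warm}

We use Lemma 3.3 of \cite{BL06}. Let $\mA$ be symmetric with zero diagonal and rows of $\ell_1$ norm at most $d$, and let $\alpha\le d$. If $|1_I^\top\mA1_J|\le\alpha\sqrt{|I||J|}$ for all disjoint sets $I,J$, then $\|\mA\|=O(\alpha(1+\log(d/\alpha)))$.

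\subsection{Proof of Proposition~\ref{prop:warm}}

Treat each dyadic weight class separately, scaled to $[1,2)$. In this subsection $\phi=c/\log^3n$ for a small constant $c$, $\eta=\eps/\log^{10}n$, and $s=\eta^{-2}\log^2n$.

\paragraph{Layers.} A \emph{bucket} on $m'$ edges is built as follows. If $m'\le ns$, we keep all the edges. Otherwise we split to degree $d=\lceil m'/n\rceil$ and apply Proposition~\ref{prop:sw}. The set $S$ of edges inside clusters forms a \emph{layer}, and we recurse on the at most $m'/2$ other edges. This takes time $\tO(m')$.

A layer records the set $D\subseteq S$ of edges deleted from $G$. It has a growing set of \emph{dead} vertices, which contains $P$. It \emph{owns} the edges of $S\setminus D$ between living vertices. When a vertex dies, its owned edges are reinserted into the data structure; they do not enter $D$.

Insertions use the logarithmic method \cite{BS80}. At the $t$-th insertion, let $2^i$ be the largest power of two dividing $t$. We build bucket $i$ from the new edge and the edges kept or owned by buckets $0,\dots,i-1$, which are discarded. An insertion costs $\tO(1)$ amortized, and $O(\log^2n)$ layers exist at any time.

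It suffices to approximate the Laplacian of the owned edges of each layer to within $O(\eta d\log n)$ in operator norm. By Proposition~\ref{prop:sw}, the total relative error is then $O(\eta\phi^{-2}\log^3n)\le\eps$. We sample edges with probability $p=s/d$ and give them weight $w_e/p$.

\paragraph{Oblivious adversary.} The dead vertices are those of $P$, and each layer samples once. The owned edges are independent of the sample. Proposition~\ref{prop:conc}(a) gives error $O(\eta d)$, and a layer has $O(ns)$ sampled edges. It causes $O(|D|/\phi)$ reinsertions, so the amortized time is $\tO(1)$.

\paragraph{Adaptive adversary.} A vertex also dies once it lies on more than $\eta d$ edges of $D$. We keep a sample of all edges of $S$ between living vertices, \emph{including deleted ones}, and output its undeleted part. Formally, take independent Bernoulli$(p)$ coins $\beta_{e,t}$. Each vertex has a stamp $t_u$, initially $0$, and the edge $e=uv$ uses the coin $\beta_e=\beta_{e,\max(t_u,t_v)}$. Put $y_e=w_e(\beta_e/p-1)$ between living vertices.

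The $t$-th \emph{refresh} sets the stamp of one vertex to $t$. By skipping geometric gaps, it takes time $\tO(s)$ with high probability; discarded edges are charged to their sampling. After processing deaths, we keep refreshing a living vertex $u$ while
\begin{enumerate}
\item $|\sum_{e\ni u}y_e|>\eta d$, or
\item more than $10\eta s$ sampled edges at $u$ lie in $D$.
\end{enumerate}
Let $r_0$ count deaths, and let $r_1,r_2$ count refreshes of the two types. Then $r_0=O(|D|/(\eta d))$.

A history of $r$ deaths and typed refreshes can be chosen in at most $(3N)^r$ ways. Given the history, the tests of the first type involve disjoint sets of coins, because a refresh retires all coins at its vertex. By Bernstein's inequality, each test fires with probability $\exp(-\Omega(\log^2n))$. A union bound over histories gives $r_1\le r_0+r_2$ at all times.

A refresh uses fresh coins, so with high probability it samples at most $2\eta s$ edges of $D$. Counting sampled edges in $D$ gives $10\eta sr_2\le|D|+2\eta s(r_1+r_2)$. Hence $r_1+r_2=O(|D|/(\eta s))$. Deaths and refreshes therefore cost $\tO(|D|/\eta)$ in total, and all stamps are at most $\poly(n)$.

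When no test fires, each vertex has $O(s)$ sampled edges, which gives the size bound. Also, the adjacency matrix $\mA_y$ of $y$ has rows of $\ell_1$ norm at most $5d$. We claim that $|1_I^\top\mA_y1_J|\le5\eta d\sqrt{|I||J|}$ for disjoint sets of living vertices with $|I|\le|J|$. If $|I|\le\eta^2|J|$, this follows from the row bound. Otherwise, fix the stamps on $I\cup J$. The sum has at most $d|I|$ independent centered terms, each with variance at most $4/p$ and magnitude at most $2/p$. It violates the bound with probability $\exp(-\Omega(\eta^2s|J|))$. There are only $n^{O(|J|)}$ choices of sets and stamps, so the claim holds with high probability.

By \cite{BL06} and the first test, $\|\mL_y\|=O(\eta d\log n)$. Removing the edges of $D$ from the graph and the sample changes the error by $O(\eta d)$, by the rule for deaths and the second test. This proves the proposition. \qed

\subsection{Proof of Lemma~\ref{lem:rec}}

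The recourse is at most the running time, which proves the first claim. In the coarse case $1/\eps\le B=\tO(1)$, so direct composition proves the second. We may therefore assume the fine case, and we return to the notation of Section~\ref{sec:init}.

\paragraph{Stars.} Each deletion from $G$ causes at most one \emph{single} deletion from $G'$. All other edges leave $G'$ in \emph{stars}: when a vertex of a layer dies or is refreshed, or its bucket is discarded, we delete all its output edges in that layer. Edges that are sampled again are reinserted. The edges that a bucket keeps without sampling count as a layer for this purpose.

At the start of an epoch, every edge of $G'$ lies in two stars, one for each endpoint in its layer. There are $\poly(n)$ stars, and each has $O(s)$ edges, except in the unsampled layers. Each vertex of the split graph in Section~\ref{sec:init} can be made to meet few stars, as follows. Cut each star into \emph{ports} of at most $\Delta$ edges. There are $\tO(1)$ layers, each with at most $3n$ vertices, so for $B=\tO(1)$ large enough there are at most $Bn$ ports. At each vertex, greedily group whole ports into copies with at most $\Delta$ edges and at most $B$ ports. Two consecutive copies together have more than $\Delta$ edges or more than $B$ ports, so $N=O(n)$. This is all that Section~\ref{sec:init} requires of $N$. Every star deletion removes the surviving edges of a set of ports.

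\paragraph{The modified algorithm.} Let $\gamma=\lam^7/\kappa$ and $q=\lfloor\gamma\Delta\rfloor$, as for an oblivious adversary, and let $q'=\lfloor\lam^4\eps\Delta\rfloor$. Add a fourth rule: $u$ enters $T$ once it lies on more than $q'$ single deletions. Let $D_\star\subseteq D$ be the set of edges of $S_j$ that belong to a deleted port. Redefine $F$ as the set of edges of $D_\star$ with no endpoint in $T$, and let $\mA$ be its adjacency matrix with weights $x$. We test the third rule only after all changes for an update of $G$ have been received and the other rules are exhausted. At those times $F$ has maximum degree at most $q$.

Give each single deletion cost $1/\eps$ and each other change cost $1$. Start a new epoch when an update of $G$ would bring the total cost above $\gamma n/(B\kappa\eps^2)$.

Suppose that the conclusion of Lemma~\ref{lem:alarm} holds. The edges of $D\setminus D_\star$ with no endpoint in $T$ have degree at most $q'$. They add at most $2q'\rho\sum_{u\notin T}f_u^2\le2\lam\eps\sum_{u\notin T}f_u^2$ to the error, so the accuracy proof of Theorem~\ref{thm:compress} goes through. If the epoch has cost $c$ so far, then $|T|=O(c/(\gamma\Delta))$. The size and time proofs then give $O(n/\eps^2)$ edges and time $\tO(1)$ per unit of cost. The amortized cost per update of $G$ is $\tO(1/\eps)$, as required.

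\paragraph{Proof that Lemma~\ref{lem:alarm} holds.} Define the \emph{state} of a vertex to be its membership in $T$ and the set of its ports that are deleted. There are at most $2^{B+1}$ states. Whether $uv\in F$ depends only on the states of $u$ and $v$. We use again that $q\rho^2\le2B\lam^3\eps^2/\kappa$.

For the norm bound, let $I,J$ be disjoint with $|I|\le|J|$, and fix the states on $I\cup J$. This fixes the edges of $F$ between $I$ and $J$, and we need only consider choices with at most $q|I|$ such edges. Let $\alpha=B\rho\sqrt q$. By Hoeffding's inequality,
\[\Pr\big[|1_I^\top\mA1_J|>\alpha\sqrt{|I||J|}\big]\le2\exp(-B^2|J|/2).\]
There are $\exp(O(B|J|))$ choices of sets and states. So with high probability, the bound holds for every configuration. By \cite{BL06}, $\|\mA\|=O(\alpha\log n)\le\lam\eps$.

For the third rule, we use the same union bound with a time attached to each part of a state. Suppose the rule fires for the $r$-th time when the other rules have added fewer than $r$ vertices. Define $u_i,F_i,\chi^i,\sigma_i$ as in Lemma~\ref{lem:alarm}. For a vertex, record for each port, and for membership in $T$, the first $i$ at which it is deleted or holds. This \emph{timed state} has $n^{O(B)}$ possible values. Let $I=\{u_1,\dots,u_r\}$. Let $J$ be the set of vertices that have a deleted port, lie in $T$, or have ever had $\chi\ne1$. The linear form in the proof of Lemma~\ref{lem:alarm} is determined by the data listed there, with $|F_i|$ replaced by the timed states on $I\cup J$.

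Let $b$ be the number of ports deleted so far. Then $|J|\le b+O(\kappa r)$, so the form belongs to a family of $\exp(O(B^2(b+\kappa r)))$ vectors independent of $\zeta$. Each is violated with probability at most $\exp(-\kappa r/(64B\lam))$. The union bound therefore excludes all $r\ge b$. Consequently the third rule adds at most $b$ more vertices than the other rules.

This is the conclusion of Lemma~\ref{lem:alarm} up to the additive term $b$. To pay for it, we give each deleted port the additional cost $\Delta$, so that $|T|=O(c/(\gamma\Delta))$ remains valid. It remains to check that this cost is $\tO(1/\eps)$ amortized. Deaths and refreshes number $\tO(\eps)$ per update, by the bounds on $r_0,r_1,r_2$. Each deletes one port, once $B$ is large enough that $\Delta$ exceeds the $O(s)$ bound on a star. They thus cost $\tO(\eps\Delta)=\tO(1/\eps)$ per update. Discarding a bucket that has a sampled layer deletes $\tO(n)$ ports. Their cost $\tO(n\Delta)$ is charged to the more than $ns$ edges on which the bucket was built. Finally, we build a bucket with no sampled layer by leaving in $G'$ those edges that are already there with their true weights. So the edges of a bucket with no sampled layer are removed as stars only when they are merged into a bucket built on more than $ns$ edges, which pays for the $\tO(n)$ ports in the same way. Such a merge absorbs whole buckets, so it removes all surviving edges of each port involved. \qed

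\end{document}
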